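\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bK}{\mathbf K}
\newcommand{\eps}{\epsilon}
\newcommand{\rd}{\mathrm d}
\numberwithin{equation}{section}

\title{Intensity moments of a beam focused by a random medium:\\ the twinkling exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we determine the growth exponents of all the intensity moments of a short-wavelength beam whose radius is comparable to the correlation radius of a smooth random medium. This regime lies between scintillation and spot dancing and was left open in [J.~Garnier and K.~S\o lna, Inverse Problems 34, 094003 (2018)]. The field forms caustics, and Berry predicted in 1977 that its moments obey universal power laws. We prove these laws for the It\^o-Schr\"odinger equation in one and two transverse dimensions, and we compute the exponents in closed form at all orders. In two dimensions they confirm Berry's values up to the eleventh moment of the intensity and correct the next two. We also prove that the empirical intensity covariance is not statistically stable in this regime.
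\end{abstract}

\noindent{\it Keywords}: Waves in random media, caustics, intensity moments, oscillatory integrals.

\section{Introduction}

Imaging from intensity correlations relies on a moment theorem, which expresses the high moments of the transmitted field in terms of its second moments. The method of Newman and Webb \cite{NW} is an example. Garnier and S\o lna \cite{GS18} analyzed it in two regimes of the white-noise paraxial model. In the scintillation regime the beam is much wider than the correlation radius of the medium. The Gaussian moment theorem then holds under strong scattering, as shown in \cite{GS16} for the fourth moment and in \cite{BN} for all moments. In the spot-dancing regime the beam is much narrower than the correlation radius, and it is merely displaced. The case of comparable radii was out of reach of the techniques of \cite{GS18}, where a loss of statistical stability was anticipated.

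In this intermediate regime the medium acts as a collection of random lenses, and the rays form caustics \cite{KW}. Berry \cite{Berry} argued that the moments of the intensity then diverge as powers of the wavenumber, with exponents that do not depend on the medium. He called them twinkling exponents, and computed the first ones by comparing the singularities in Arnold's lists; see also \cite{BU}. Hannay \cite{Hannay} studied the one-dimensional phase screen asymptotically, and an experiment is reported in \cite{WBU}. To our knowledge the laws have not been proved for a two-dimensional screen or for an extended medium, and no formula for all orders was available in two transverse dimensions. The difficulty is that high moments are governed by rare singularities of arbitrarily large codimension, which cannot be classified.

In this paper we prove the twinkling laws for the It\^o-Schr\"odinger equation and find all the exponents. No classification is used. We start from the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}, which bounds an oscillatory integral by the area of a set on which the phase is almost constant. They used it to find the convergence exponent of the two-dimensional Tarry problem, whose one-dimensional version was solved in \cite{AKC}. That exponent does not determine the twinkling exponents. The main new step is a sharp bound on the probability that the phase is almost constant along a thin curved strip. Its multiscale description of a polynomial is in the spirit of \cite{PSS}. The lower bounds make Berry's scaling argument rigorous.

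The paper is organized as follows. Section~\ref{sec:mom} introduces the moments and the exponents. Section~\ref{sec:model} presents the model and the main result. Polynomial phases are studied in Section~\ref{sec:poly}, and the transmitted field in Section~\ref{sec:field}. Section~\ref{sec:con} contains concluding remarks.

\section{The intensity moments}
\label{sec:mom}

The transverse dimension is $d\in\{1,2\}$. A plane wave illuminates a mask $U$ in the plane $z=0$, and a camera records the intensity $|\phi(L,x)|^2$ in the plane $z=L$. We denote by $h$ a small dimensionless wavelength. The prediction of \cite{Berry} is as follows.

\begin{conjecture}
\label{conj}
For a smooth random medium, $\EE[|\phi(L,x)|^{2n}]$ grows like a power of $1/h$ that depends only on $n$ and $d$.
\end{conjecture}

We now define the exponents. They come from the phases
\begin{equation}
\label{eq:Phi0}
\Phi^0(y)=\sum_{j=1}^d y_j^{K_j},
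\end{equation}
where $\bK=(K)$ if $d=1$, and $\bK=(K,K)$ or $(K+1,K)$ if $d=2$, for an integer $K\ge2$. With $w_j=1/K_j$ we set
\begin{equation}
\label{eq:nu}
\beta_\bK=\frac d2-\sum_j w_j,\quad
\kappa_\bK=\sum_{\alpha\in\mathbb N^d\setminus\{0\}}(1-w\cdot\alpha)_+-d\,w_d,\quad
\nu_d(p)=\max_\bK\,(p\beta_\bK-\kappa_\bK).
\end{equation}
As we will see, the singularity \eqref{eq:Phi0} produces a field of size $h^{-\beta_\bK}$ with probability $h^{\kappa_\bK}$.

Let
\[
N_K=\frac{K(K+3)}2,\qquad q_K=\frac{K(K+1)(K+2)}6 .
\]
For $d=2$, $N_K$ is the number of $\alpha$ with $1\le|\alpha|\le K$, and $q_K$ is the sum of $\alpha_1$ over these indices. Hence $\kappa_\bK=N_K-q_K(w_1+w_2)-2/K$. For $d=1$ we have $\kappa_\bK=(K-1)/2-1/K$. Order the lines in \eqref{eq:nu} by slope and intersect consecutive ones. This shows that $\nu_d=0$ on $(0,4]$, and that $\nu_d$ is linear between the following break points, where $K\ge2$:
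\begin{align}
\nu_1(p)&=p/2-K &&\text{at } p=1+K(K+1)/2, \label{eq:b1}\\
\nu_2(p)&=p-N_K+2/K &&\text{at } p=q_K, \label{eq:bA}\\
\nu_2(p)&=p-N_K-2/(K+1) &&\text{at } p=q_K+2. \label{eq:bB}
\end{align}
The first values are
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccccc}
n&2&3&4&5&6&7&8&9&10&11&12&13\\ \hline
\nu_1(2n)&0&\frac13&\frac34&\frac54&\frac95&\frac{12}5&3&\frac{11}3&\frac{13}3&5&\frac{40}7&\frac{45}7\\
\nu_2(2n)&0&\frac13&1&\frac53&\frac52&\frac72&\frac92&\frac{11}2&\frac{13}2&\frac{38}5&\frac{44}5&10
\end{array}
\]
For $d=1$, and for $d=2$ with $n\le11$, these are Berry's values. His values for $d=2$ and $n=12,13$ are $87/10$ and $157/16$, which come from the singularities $W_{12}$ and $W_{13}$. The quintic $y_1^5+y_2^5$ gives larger ones.

\section{The white-noise paraxial model}
\label{sec:model}

\subsection{The intermediate regime}

The model of \cite{GS18} is $2ik_o\,\rd\phi+\Delta\phi\,\rd z+k_o^2\phi\circ\rd B=0$, where $B$ is a Brownian field. Its spot-dancing regime has the transverse covariance $\varepsilon^{-2}\gamma_0(\varepsilon x)$ and a beam of radius of order one. We keep this medium, widen the beam to the correlation radius $\varepsilon^{-1}$, and observe it at the focusing distance $\varepsilon^{-2/3}$. In these units, with $h=\varepsilon^{4/3}/k_o$ and $\gamma=\gamma_0/4$, we obtain the following problem.

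\begin{definition}
\label{def:reg}
In the intermediate regime, $h\to0$ and the field solves the Stratonovich equation
\begin{equation}
\label{eq:IS}
ih\,\rd\phi+\frac{h^2}2\Delta\phi\,\rd z+\phi\circ\rd B=0,\qquad \phi(0,\cdot)=U .
\end{equation}
Here $B$ is a centered real Gaussian field with $\EE[B(z,y)B(z',y')]=(z\wedge z')\gamma(y-y')$. The covariance $\gamma\ne0$ is smooth and integrable. The mask $U\neq0$ is in $C_c^\infty(\RR^d;\mathbb C)$. Neither depends on $h$.
\end{definition}

Equation \eqref{eq:IS} is well posed and conserves the $L^2$ norm \cite{DP}. The spectrum $\hat\gamma$ is positive on an open set, which has two consequences. First, the derivatives of $B(z,\cdot)$ at a point form nondegenerate Gaussian vectors. Second, on any ball $B$ has full support among the continuous $C^k$-valued paths that start from zero. Indeed, a compactly supported distribution whose Fourier transform vanishes on an open set is zero.

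\subsection{The twinkling exponents}

We can now state the main result of the paper.

\begin{theorem}
\label{thm}
Consider the regime of Definition~\ref{def:reg} with $d\in\{1,2\}$. For all $L>0$, $x\in\RR^d$, $p>0$ and $\eps>0$ there are $c,C>0$ such that, for $h$ small enough,
\begin{equation}
\label{eq:main}
c\,h^{-\nu_d(p)}\le\EE\big[|\phi(L,x)|^p\big]\le C\,h^{-\nu_d(p)-\eps}.
\end{equation}
Moreover, for each $\bK$ there is $c>0$ such that
\begin{equation}
\label{eq:tail}
\PP\big(|\phi(L,x)|\ge c\,h^{-\beta_\bK}\big)=h^{\kappa_\bK+o(1)} .
\end{equation}
\end{theorem}

Thus Conjecture~\ref{conj} holds at every point and every distance. The normalized $n$th moment of the intensity, which is $n!$ for Gaussian speckle, is here $h^{-\nu_d(2n)+o(1)}$. For instance, when $d=2$ the squared intensity at one pixel has relative variance $h^{-1+o(1)}$.

Averaging over the camera does not restore statistical stability. For a bounded open set $A_o$, the empirical intensity covariance of \cite{GS18} at zero shift is
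\[
C_o=\frac1{|A_o|}\int_{A_o}|\phi(L,x)|^4\rd x-\Big(\frac1{|A_o|}\int_{A_o}|\phi(L,x)|^2\rd x\Big)^2 .
\]

\begin{prop}
\label{prop:unstable}
For every $M>0$, the probabilities $\PP(C_o>M)$ and $\PP(C_o<1/M)$ are bounded away from zero as $h\to0$. Hence no deterministic multiple of $C_o$ converges to one in probability.
\end{prop}

Both results are proved in Section~\ref{sec:field}.

\section{The stationary sets of a polynomial phase}
\label{sec:poly}

For a real polynomial $P$ let
\[
\sigma_h(P)=\sup_{t\in\RR}\big|\{y\in[0,1]^d:\ |P(y)-t|\le h\}\big| .
\]
By \cite[Theorem 1.1]{BGZZ}, if $P$ has degree at most $D$ and $Q\subset[0,1]^d$ is a box with sides parallel to the axes, then $|\int_Qe^{iP/h}|\le C_D\,\sigma_h(P)$. Integrating an amplitude $\mathcal A$ by parts once in each variable, we get
\begin{equation}
\label{eq:ss}
\Big|\int_{[0,1]^d}\mathcal A\,e^{iP/h}\Big|\le C_D\|\mathcal A\|_{C^2}\,\sigma_h(P).
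\end{equation}
The next proposition is the core of the paper.

\begin{prop}
\label{prop:poly}
Let $K\ge2$, and let $p$ be the corresponding break point in \eqref{eq:b1}, \eqref{eq:bA} or \eqref{eq:bB}. Let $P_0$ have degree at most $D$, where $D\ge K+1$, and coefficients in $[-1,1]$. Let
\[
P(y)=P_0(y)+\sum_{1\le|\alpha|\le K+1}c_\alpha y^\alpha,
\]
with $c_\alpha$ independent and uniform on $[-1,1]$. Then, for every $\eps>0$,
\[
\EE[\sigma_h(P)^p]\le C_{D,\eps}\,h^{dp/2-\nu_d(p)-\eps},\qquad 0<h<1.
\]
\end{prop}

In the proof, $A\lesssim B$ means $A\le C_{D,\eps}B$, and $A\lessapprox B$ means $A\lesssim h^{-C_D\eps}B$. All sets and functions are semialgebraic, with complexity bounded in terms of $D$ and $\eps$. We use three standard facts \cite{BCR}.
\begin{itemize}
\item[(S1)] Such a subset of $\RR$ is a union of boundedly many intervals.
\item[(S2)] Let such a function $g$ have oscillation at most $A$ on an interval of length $\ell$. Then, on a subinterval of length $\gtrsim\ell$, it is smooth and $|g^{(j)}|\lesssim A\ell^{-j}$ for $1\le j\le4$. To see this, take a subinterval on which $g',\dots,g^{(5)}$ have constant signs, and bound each monotone derivative by difference quotients.
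\item[(S3)] For a polynomial $f$ of one variable, the set $\{|f|\le AR,\ |f'|\ge h^\eps A\}$ is covered by $\lessapprox1$ intervals of length $R$. This follows from (S1).
\end{itemize}

\begin{proof}
Let $\lambda=dp/2-\nu_d(p)$, so that $\lambda\le p$. Since $\eps$ is arbitrary, a dyadic summation reduces the claim to
\begin{equation}
\label{eq:weak}
\PP(\sigma_h(P)>\delta)\lessapprox h^\lambda\delta^{-p},\qquad h\le\delta\le1 .
\end{equation}

If $d=1$ and $\sigma_h(P)>\delta$, then $|P-t|\le h$ on an interval of length $\gtrsim\delta$. By Markov's inequality for polynomials, $|P^{(a)}|\lesssim h\delta^{-a}$ for $1\le a\le K$ at one of $\lesssim\delta^{-1}$ grid points. The probability is therefore $\lesssim\delta^{-1}\prod_{a=1}^Kh\delta^{-a}$, which is \eqref{eq:weak}.

Now let $d=2$. We write $y=(u,v)$ and $P=\sum_bp_b(u)v^b$, and we call $p_b$ the $b$th row of $P$. Suppose that $E=\{|P-t|\le h\}\cap[0,1]^2$ has area larger than $\delta$.

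\medskip\noindent{\it Step 1: a curved strip.}
Let $m(\ell)$ be the largest area of $E$ in a square of side $\ell$ with sides parallel to the axes. Choose a dyadic $\ell_1\le1$ that maximizes $m(\ell)\ell^{-\eps}$, and let $Q$ be a square that achieves $m=m(\ell_1)$. Since $\delta\ell_1^\eps\le m\le\ell_1^2$, we have $\ell_1\ge h$ and $m\ge h^\eps\delta$.

Let $X_1$ be the set of $u$ for which the vertical section of $E\cap Q$ has length at least $m/(4\ell_1)$. Define $X_2$ likewise with horizontal sections. Then $E\cap(X_1\times X_2)$ has area at least $m/2$. If all the components of $X_1$ and $X_2$ were shorter than $s\ell_1$, with $s$ dyadic, then (S1) would give $m\lesssim m(s\ell_1)\le s^\eps m$. Hence one component has length $\gtrsim\ell_1$.

After exchanging $u$ and $v$ if necessary, we get an interval $X$ of length $\gtrsim\ell_1$ and a dyadic $\ell_2\le\ell_1$ with the following properties. We have $\ell_1\ell_2\gtrsim h^\eps\delta$, and above each $u\in X$ the set $E\cap Q$ contains a vertical segment of length $\gtrsim\ell_2$. Let $\psi(u)$ be the midpoint of the lowest segment of maximal length. Markov's inequality gives
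\begin{equation}
\label{eq:markov}
|\partial_v^j(P-t)(u,\psi(u))|\lesssim h\ell_2^{-j},\qquad j\ge0,\ u\in X .
\end{equation}

\noindent{\it Step 2: the scales of the strip.}
Let $A_0=h$. For $1\le j\le D$, let $A_j$ be the smallest of the numbers $h^{1-k\eps}$, $k\in\mathbb N$, that bounds $|\partial_v^jP(u,\psi(u))|$. By (S1) we can shorten $X$ by a bounded factor so that the $A_j$ do not depend on $u$. If $A_j>h$, the derivative is at least $h^\eps A_j$ in modulus.

Let $H(R)=\max_jA_jR^j$, and let $\mu(R)$ be the largest maximizing index. Then $\mu$ is nondecreasing, and $H(\ell_2)\lessapprox h$ by \eqref{eq:markov}. Taylor's formula gives
\begin{equation}
\label{eq:taylor}
|\partial_v^b(P-t)(u,v)|\lesssim H(R)R^{-b}\qquad\text{if }u\in X,\ |v-\psi(u)|\le R .
\end{equation}
Let $R_b$ be the smallest $R\in[\ell_2,\ell_1]$ with $\mu(R)\ge b+2$, and set $R_b=\ell_1$ if there is none. Define $L_b=H(R_b)R_b^{-b}$.

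Choose $K+2$ points $u_0,\dots,u_{K+1}$ of $X$ in a fixed grid of mesh comparable to $\ell_1$. (In one case $X$ is first shortened again by a bounded factor; see Step 5.) We call configuration the list formed by the orientation, the scales $\ell_1,\ell_2$, the numbers $A_j$, the points $u_i$, and a grid square of side $3\ell_1$ that contains $Q$. For given $\ell_1,\ell_2$ there are $\lesssim\ell_1^{-2}$ configurations, and there are $\lessapprox1$ pairs $(\ell_1,\ell_2)$.

\medskip\noindent{\it Step 3: the probability of a configuration.}
We reveal the rows from the top down. The rows above $b$ locate each $\psi(u_i)$ in $\lessapprox1$ intervals of length $R_b$. If $R_b=\ell_1$, the square already does this. Otherwise let $\mu=\mu(R_b)\ge b+2$. At $(u_i,\psi(u_i))$ we have
\[
|\partial_v^{\mu-1}P|\le A_\mu R_b,\qquad|\partial_v^\mu P|\ge h^\eps A_\mu .
\]
These conditions involve only rows above $b$, and (S3) applies.

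Evaluate \eqref{eq:taylor} at the center of the interval that contains $\psi(u_i)$. This places $p_b(u_i)$, or $p_0(u_i)-t$ when $b=0$, in one of $\lessapprox1$ intervals of length $L_b$ determined by the higher rows. The divided difference $p_b[u_0,\dots,u_a]$ is thus confined to $\lessapprox1$ intervals of length $L_b\ell_1^{-a}$. The unknown level $t$ matters only if $a=b=0$. This divided difference is $c_{(a,b)}$ plus a function of the $c_{(a',b)}$ with $a'>a$. The configuration therefore has probability
\begin{equation}
\label{eq:conf}
\lessapprox\prod_{1\le a+b\le K+1}\min(1,L_b\ell_1^{-a})\le\prod_{1\le a+b\le K+1}(L_b\ell_1^{-a})^{\omega_{ab}}
\end{equation}
for any weights $\omega_{ab}\in[0,1]$.

\medskip\noindent{\it Step 4: the choice of weights.}
Let $n_b=\sum_a\omega_{ab}$, and let $n_b=0$ for $b<0$. We have
\[
L_b=H(\ell_2)\ell_2^{-b}\exp\int_{\ell_2}^{R_b}(\mu(R)-b)\frac{\rd R}R .
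\]
For $R\in[\ell_2,\ell_1)$, the inequality $R<R_b$ means that $b\ge\mu(R)-1$. Multiplying \eqref{eq:conf} by $\ell_1^{-2}$, we obtain the bound
\begin{equation}
\label{eq:total}
\lessapprox\ \ell_2^{-2}\prod_{a,b}(h\ell_1^{-a}\ell_2^{-b})^{\omega_{ab}}\ \exp\int_{\ell_2}^{\ell_1}\big(e(\mu(R))-2\big)\frac{\rd R}R,
\qquad e(\mu)=\sum_{b\ge\mu-1}(\mu-b)n_b .
\end{equation}
Take $\omega_{ab}=1$ for $1\le a+b\le K$ and $\omega_{ab}=0$ otherwise, with one exception:
\[
\omega_{K+1,0}=\frac2{K+1}\quad\text{if }p=q_K+2,\qquad\qquad\omega_{0,K}=1-\frac2K\quad\text{if }p=q_K .
\]
In both cases the factor before the exponential in \eqref{eq:total} equals $h^\lambda(\ell_1\ell_2)^{-p}$, which is $\lessapprox h^\lambda\delta^{-p}$. It remains to control the exponential.

Clearly $e(0)\le0$, and $e(\mu)\le1$ for $\mu\ge K+1$. For $1\le\mu\le K$ let $j=K+1-\mu$. If $p=q_K+2$, then $n_0\le K+1$ and $n_b=K+1-b$ for $1\le b\le K$, so that
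\[
e(\mu)\le j+1-\frac{j^3-j}6\le2 .
\]
This proves \eqref{eq:weak} for $p=q_K+2$.

If $p=q_K$, the bound on $e(\mu)$ increases by $2(j-1)/K$. It is still at most $2$, except for $j=2$, where it is $2+2/K$. When $K=2$ and $j=2$ we have directly $e(1)=n_0-n_2=2$. We are left with $p=q_K$ and $K\ge3$. The exception $\mu(R)=K-1$ occurs between $r_1=R_{K-3}$ and $r_2=R_{K-2}$, and the exponential is at most $(r_2/r_1)^{2/K}$.

\medskip\noindent{\it Step 5: the curvature of the strip.}
We may assume that $r_2/r_1\ge h^{-3\eps}$ and that $h$ is small, since otherwise the loss is $\lessapprox1$. We show that \eqref{eq:conf}, with the above weights, can be improved by the factor $r_1/r_2$.

Let $G=A_{K-1}$ and $F=\partial_v^{K-3}(P-t)$. Then $L_{K-3}=Gr_1^2$ and $L_{K-2}=Gr_2$. At $(u,\psi(u))$ we have
\[
|F|\le Gr_1^2,\qquad|F_v|\le Gr_1,\qquad|F_{vv}|\ge h^\eps G,\qquad|\partial_v^jF_{vv}|\le Gr_2^{-j}\quad(j\ge0).
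\]
Hence $F_v(u,\cdot)$ has a unique zero $\psi_*(u)$ within distance $2h^{-\eps}r_1$ of $\psi(u)$. At this zero $|F_{vv}|\ge h^\eps G/2$, and $g(u)=F(u,\psi_*(u))$ satisfies $|g|\lessapprox Gr_1^2$. The oscillation of $\psi_*$ is $\lesssim\ell_1$. By (S2) we can shorten $X$ so that $|\psi_*'|\lesssim1$ and $|g^{(4)}|\lessapprox Gr_1^2\ell_1^{-4}$ on $X$.

We have $F=g(u)+\frac12F_{vv}(u,\psi_*)(v-\psi_*)^2+O(|v-\psi_*|^3)$. Restricting this expansion to a tangent line of $\psi_*$ gives
\[
\frac{\rd^4}{\rd s^4}F\big(u+s,\psi_*(u)+s\psi_*'(u)\big)\Big|_{s=0}=g^{(4)}(u)+3F_{vv}(u,\psi_*(u))\,\psi_*''(u)^2 .
\]
The left side is $\lesssim1$, because $P$ has bounded coefficients. Therefore
\[
\ell_1^2|\psi_*''|\lessapprox r:=r_1(1+\sqrt\rho),\qquad\rho:=\ell_1^4/L_{K-3}.
\]
In particular $\psi(u_2)$ is within distance $\lessapprox r$ of the value extrapolated linearly from $\psi(u_0)$ and $\psi(u_1)$.

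We now treat row $K-2$ again, assuming that $r\le r_2$. Given the higher rows, each of $p_{K-2}(u_0)$ and $p_{K-2}(u_1)$ lies in a set of measure $\lessapprox L_{K-2}$, as in Step 3. Given also these two values, (S3) applied to $F_v$ locates $\psi(u_0)$ and $\psi(u_1)$ in $\lessapprox1$ intervals of length $r_1$. This locates $\psi(u_2)$ in $\lessapprox1$ intervals of length $r$. By \eqref{eq:taylor}, $p_{K-2}(u_2)$ then lies in a set of measure $\lessapprox Gr$. The map from the first three coefficients of the row to these three values has determinant $\gtrsim\ell_1^3$. The row thus has conditional probability
\[
\lessapprox L_{K-2}^2\,Gr\,\ell_1^{-3}=\frac r{r_2}\prod_{a=0}^2L_{K-2}\ell_1^{-a}.
\]
For $r>r_2$ this bound is already contained in Step 3.

Finally, the index $(a,b)=(4,K-3)$ had weight zero. It supplies the further factor $\min(1,1/\rho)$ in \eqref{eq:conf}. The total improvement is
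\[
\frac{r_1}{r_2}(1+\sqrt\rho)\min(1,1/\rho)\le2\,\frac{r_1}{r_2}.
\]
This absorbs the loss $(r_2/r_1)^{2/K}$ and proves \eqref{eq:weak}.
\end{proof}

\section{The transmitted field in the intermediate regime}
\label{sec:field}

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(h^m)$ for every $m$. We write $X\prec Y$ if $|X|\le h^{-\eps'}Y$ w.o.p.\ for every $\eps'>0$.

\subsection{The field as an oscillatory integral}

Let $H_h^k$ be the Sobolev space defined with the derivatives $h\nabla$. Each commutator of $h\nabla$ with $B/h$ is independent of $h$. It\^o's formula and the Burkholder and Gronwall inequalities thus give, for all $k$ and $p$,
\begin{equation}
\label{eq:apriori}
\EE\|\phi(L)\|_{H_h^k}^p\le C,\qquad\EE\int|x|^2|\phi(L,x)|^2\rd x\le C .
\end{equation}
In particular $\EE|\phi(L,x)|^p\le Ch^{-dp/2}$ for all $p$. We may therefore discard any event of probability $O(h^m)$ with $m$ large.

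The function $e^{-iB/h}\phi$ solves pathwise the Schr\"odinger equation with Hamiltonian $\frac12(-ih\nabla+\nabla B)^2$, whose coefficients are continuous in $z$. The same holds with $B$ replaced by $\tilde B(z)=B(z)-B(L)$. Approximate solutions are compared with $\phi$ by Duhamel's formula and the conservation of the norm.

We split the medium into a thin first layer, which supplies the randomness, and the rest. Fix a ball $\mathcal B$ that contains the unit neighborhood of the support of $U$, and a larger concentric ball $\mathcal B'$.

\begin{lemma}
\label{lem:layer}
Given $k$ and $M$ there are $k'$ and $C$ with the following property. Suppose that $\sup_{z\le z_*}\|B(z)\|_{C^{k'}(\mathcal B')}\le M$ and $z_*\le1/C$. Then $\phi(z_*)=ae^{iS/h}+O(h^{10})$ in $L^2$, where $a$ is supported in $\mathcal B$, $S$ is real, and
\[
\|a-U\|_{C^k}\le C(z_*+h),\qquad\|S-B(z_*)\|_{C^k(\mathcal B)}\le Cz_* .
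\]
Moreover, the derivative of $S-B(z_*)$ with respect to $B$, in a direction of norm one in the above sense, has $C^k(\mathcal B)$ norm at most $Cz_*$.
\end{lemma}

\begin{proof}
This is the WKB expansion before the first caustic. The function $s=S-B$ solves $\partial_zs=-\frac12|\nabla s+\nabla B|^2$ with $s(0)=0$. For short distances the method of characteristics gives the bounds on $s$ and on its linearization. The amplitude is a finite sum $\sum h^ja_j$, whose terms solve the transport equations along these characteristics.
\end{proof}

Let $\mathcal Jf(y)$ be the vector of the derivatives of $f$ at $y$ of orders $1$ to $D$, and let $N$ be its length. With $\theta=\mathcal JB(z_*,y_*)$, Gaussian regression gives
\begin{equation}
\label{eq:reg}
B(z,y)=B'(z,y)+\frac z{z_*}\sum_\alpha\theta_\alpha e_\alpha(y),\qquad z\le z_* .
\end{equation}
Here $B'$ is independent of $\theta$, the $e_\alpha$ are smooth and do not depend on $z_*$, and the $\mathcal Je_\alpha(y_*)$ form the canonical basis. The covariance of $\theta$ is $z_*$ times a fixed invertible matrix. For fixed $B'$, the hypothesis of Lemma~\ref{lem:layer} defines a convex set of values of $\theta$. On this set, for $y\in\mathcal B$,
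\begin{equation}
\label{eq:jac}
\partial_\theta\,\mathcal JS(y)=I+O(z_*+|y-y_*|).
\end{equation}

We treat the rest of the medium backward from the camera. Fourier inversion gives
\begin{equation}
\label{eq:inv}
\phi(L,x)=(2\pi h)^{-d}\int\langle\phi(L),g_\xi\rangle\,\rd\xi,\qquad g_\xi(y)=e^{i\xi\cdot(y-x)/h-|y-x|^2/2h}.
\end{equation}
Let $I_\chi$ denote this integral with an additional factor $\chi(\xi)$. Fix a small $\eps>0$ and let $\tau=h^\eps$. Since $\|g_\xi\|_{H_h^{-k}}\le C_k(1+|\xi|)^{-k}$, \eqref{eq:apriori} shows that the region $|\xi|\ge1/\tau$ contributes $O(h)$ w.o.p. Let $z_j=(j+1)\tau$ for $0\le j\le d$.

\begin{prop}
\label{prop:rep}
Let $\chi$ be supported in a ball of radius $\tau^3$ contained in $\{|\xi|\le2/\tau\}$, with $|\partial^\alpha\chi|\le C_\alpha\tau^{-3|\alpha|}$. Fix $D$. For each $j$ there are an event $G_j$, a function $b$ and a real function $\Psi$, all determined by the increments of $B$ in $[z_j,L]$, with the following properties.
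\begin{itemize}
\item[(i)] W.o.p.\ one of the events $G_j$ occurs.
\item[(ii)] On $G_j$ we have $\|b\|_{C^2}\le\tau^{-C}$, where $C$ is an absolute constant. Also $|\partial^\alpha\Psi|\le\tau^{-5|\alpha|}$ for $1\le|\alpha|\le D+1$, within distance $\tau^6$ of the support of $b$.
\item[(iii)] W.o.p., if $G_j$ occurs and $a,S$ are given by Lemma~\ref{lem:layer} with $z_*=z_j$, then
\begin{equation}
\label{eq:rep}
I_\chi=h^{-d/2}\int a\,\bar b\,e^{i(S-\Psi)/h}\rd y+O(h).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
{\it The rays.} Solve $\rd y_z=\xi_z\rd z$, $\rd\xi_z=\nabla B(\rd z,y_z)$ backward from $(y_L,\xi_L)=(x,\xi)$. The derivatives of this flow solve linear equations driven by the martingales $\int\partial^\alpha B(\rd z,y_z)$, whose brackets are deterministic. Their suprema in $z$ therefore have moments of all orders, uniformly in the final data \cite[Section 4.6]{Kunita}. By Sobolev embedding, each derivative is $\prec1$ uniformly for $z\le L$ and $|\xi|\le3/\tau$. The same holds for the inverse of the linearized flow, which is symplectic. Likewise $y_z,\xi_z\prec1/\tau$. Each derivative of $B$ is $\prec1$ for $|y|\le1/h$, and $\prec1+|y|$ everywhere.

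\smallskip\noindent{\it A plane without caustic.} Let $(Y_z,\Xi_z)=\partial_\xi(y_z,\xi_z)$, evaluated at the center of the ball. The columns of this matrix span a Lagrangian subspace. Hence
\[
Y_{z_0}=O\,\mathrm{diag}(\cos t_i)\,V,\qquad\Xi_{z_0}=O\,\mathrm{diag}(\sin t_i)\,V,
\]
with $O$ orthogonal and $\|V^{\pm1}\|\prec1$. Burkholder's inequality gives $\Xi_z-\Xi_{z_0}\prec\tau^{1/2}$ for $z\in[z_0,z_d]$, so that $Y_{z_j}-Y_{z_0}-j\tau\Xi_{z_0}\prec\tau^{3/2}$. For each $i$, the inequality $|\cos t_i+j\tau\sin t_i|\le\tau/4$ holds for at most one $j$. There are $d$ indices $i$ and $d+1$ indices $j$. Thus w.o.p.\ some $j$ satisfies $\|Y_{z_j}^{-1}\|\le\tau^{-2}$.

Let $G_j$ be the event that this inequality holds, together with the above bounds on $[z_j,L]$ for the flow and for $\tilde B$, up to a large order and with a small enough $\eps'$. This proves (i). On $G_j$ the map $\xi\mapsto y_{z_j}$ is a diffeomorphism on the concentric ball of radius $2\tau^3$. We denote its inverse by $\xi_0(y)$. Its derivatives of order $k\ge1$ are at most $\tau^{-4k}$.

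\smallskip\noindent{\it Gaussian beams.} We use the expansion of a propagated coherent state \cite{CR} for the Hamiltonian $\frac12|\eta+\nabla\tilde B|^2$. It gives approximate solutions of \eqref{eq:IS} of the form
\begin{align*}
g_\xi(z,y)&=e^{i(\tilde B(z,y)+\Theta)/h}\sum_{m=0}^Jh^{m/2}\pi_m\Big(z,\xi,\frac{y-y_z}{\sqrt h}\Big),\qquad g_\xi(L)=g_\xi,\\
\Theta&=s_z+\eta_z\cdot(y-y_z)+\tfrac12(y-y_z)\cdot\Gamma_z(y-y_z).
\end{align*}
Here $\eta_z=\xi_z-\nabla\tilde B(z,y_z)$ and $s_z$ is the action. If $(Y^c,\Xi^c)$ is the solution of the linearized ray equations in $(y,\eta)$ with final value $(I,iI)$, then $\Gamma=\Xi^c(Y^c)^{-1}$ and $\pi_0=(\det Y^c)^{-1/2}$. The symplectic identity gives $\mathrm{Im}\,\Gamma=(Y^cY^{c*})^{-1}$ and $\|(Y^c)^{-1}\|\le\|\Xi^c\|$.

The $\pi_m$ are polynomials in their last variable. They are obtained by integrating in $z$ polynomial expressions in the linearized flow and in the derivatives of the Hamiltonian along the ray. No regularity in $z$ is needed beyond continuity. For fixed $J$, their coefficients and any fixed number of their derivatives in $\xi$ are bounded by a fixed power of $1/\tau$. The residual has $L^2$ norm at most $h^{(J+3)/2}\tau^{-C_J}$. Taking $J=20$ and $\eps$ small, we obtain
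\[
I_\chi=\langle\phi(z_j),W\rangle+O(h),\qquad W=(2\pi h)^{-d}\int\chi(\xi)g_\xi(z_j,\cdot)\,\rd\xi .
\]

\noindent{\it The integral over $\xi$.} Since $y_L=x$ is fixed, we have $\partial_\xi s_z=(\partial_\xi y_z)^T\eta_z$. Hence $\partial_\xi\Theta=0$ at $\xi=\xi_0(y)$. The Hessian $\Theta''$ at this point has imaginary part $Y^T(\mathrm{Im}\,\Gamma)Y$, where $Y=\partial_\xi y_{z_j}$. Moreover $\mathrm{Im}\,\Theta\ge\tau^C|\xi-\xi_0(y)|^2$ on the ball.

Substitute $\xi=\xi_0(y)+\sqrt h\,\zeta$ and expand to a fixed order in $\sqrt h$. The Gaussian decay in $\zeta$ controls the remainders. It also shows that $W$ is negligible outside the domain of $\xi_0$. We get $W=h^{-d/2}be^{i\Psi/h}+O(h^2)$ uniformly, where $b$ is supported in the image of the support of $\chi$ and
\begin{equation}
\label{eq:b0}
\nabla\Psi(y)=\xi_{z_j}\big|_{\xi=\xi_0(y)},\qquad
b=(2\pi)^{-d/2}\chi\,\pi_0\det(-i\Theta'')^{-1/2}\big|_{\xi=\xi_0(y)}+O_{C^2}(h^{1/2}\tau^{-C}).
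\end{equation}
This gives (ii). Lemma~\ref{lem:layer}, whose hypothesis holds w.o.p.\ with $M=1$, then gives (iii).
\end{proof}

\subsection{The upper bound on the moments}

By H\"older's inequality it is enough to prove the upper bound in \eqref{eq:main} at a break point $p$, associated with an integer $K$. Take $D\ge\max(K+1,2/\eps)$. In this subsection the constant $C$ in an exponent depends only on $K$.

A partition of unity reduces \eqref{eq:inv} to a sum of $\tau^{-C}$ terms $I_\chi$. Fix $\chi$ and $j$, and condition on the increments of $B$ in $[z_j,L]$, on the event $G_j$. Cover $\mathcal B$ by a fixed family of $\tau^{-C}$ cubes $y_*+\tau^7[0,1]^d$, and keep those that meet the support of $a\bar b$. On such a cube let $P$ be the Taylor polynomial of degree $D$, without its constant term, of
\[
y\mapsto(S-\Psi)(y_*+\tau^7y).
\]
By Proposition~\ref{prop:rep}(ii), the coefficients of $P$ are at most one and the remainder is $O(h^4)$. By \eqref{eq:ss} and \eqref{eq:rep}, w.o.p.
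\[
|I_\chi|\le h^{-d/2}\tau^{-C}\sum_{\text{cubes}}\sigma_h(P)+O(1).
\]

The function $\Psi$ is now fixed, and $S$ is independent of the conditioning. By Lemma~\ref{lem:layer}, $\mathcal JS(y_*)\prec\tau^{1/2}$. By \eqref{eq:reg} and \eqref{eq:jac}, the law of $\mathcal JS(y_*)$, restricted to the event on which the lemma applies, has density $O(\tau^{-N/2})$. It therefore suffices to integrate $\tau^{-N/2}\sigma_h(P)^p$ over $\mathcal JS(y_*)$ in a cube of side $h^{-\eps/N}\tau^{1/2}$.

We integrate first over the derivatives of order at most $K+1$, using Proposition~\ref{prop:poly}. The change of variables to the coefficients of $P$, together with their share of the density, costs a factor $\tau^{-C}$. Each of the other derivatives costs a factor $h^{-\eps/N}$. Hence
\[
\EE|\phi(L,x)|^p\le C_\eps\,h^{-\nu_d(p)-C\eps}.
\]
Since $\eps$ is arbitrary, this is the upper bound in \eqref{eq:main}.

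\subsection{The lower bound on the moments}
\label{sec:low}

Fix $\bK$. We prove that
\begin{equation}
\label{eq:low}
\PP\big(|\phi(L,x)|\ge c\,h^{-\beta_\bK}\big)\ge c\,h^{\kappa_\bK}.
\end{equation}
This implies the lower bound in \eqref{eq:main}. It also implies \eqref{eq:tail}: the reverse inequality follows from Chebyshev's inequality, at a value of $p$ for which $\bK$ achieves the maximum in \eqref{eq:nu}.

Translate the coordinates so that $U(0)\ne0$. A frame $f=(y^0,\vartheta)$ is the change of variables $y\mapsto y^0+(y_1,y_2+\vartheta y_1)$ if $d=2$, and simply $y\mapsto y^0+y$ if $d=1$. We say that $\Phi$ is flat in $f$ if
\[
|\partial^\alpha(\Phi\circ f)(0)|\le\eta\,h^{1-w\cdot\alpha}\qquad\text{whenever }0<w\cdot\alpha<1 .
\]

\begin{lemma}
\label{lem:flat}
Given $M$, the following holds for $\eta$ small enough and then $h$ small enough. Suppose that $\|\Phi-\Phi^0\|_{C^{K+4}(\mathcal B)}\le\eta$, and consider the frames with $|y^0|,|\vartheta|\le\eta$.
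\begin{itemize}
\item[(i)] The set of frames in which $\Phi$ is flat has measure at most $Ch^{dw_d}$.
\item[(ii)] Let $\mathcal A$ be supported in $\mathcal B$, with $\|\mathcal A\|_{C^2}\le M$ and $|\mathcal A(0)|\ge1/M$. If $\Phi$ is flat in some frame, then $|\int\mathcal Ae^{i\Phi/h}|\ge c\,h^{\sum_jw_j}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\bK=(K+1,K)$, and consider the map that sends $f$ to the derivatives of $\Phi\circ f$ at $0$ of indices $(K,0)$, $(0,K-1)$ and $(1,K-1)$. For $\Phi^0$ this map is $K!\,((K+1)y_1^0+\vartheta^K,\,y_2^0,\,\vartheta)$. For $\Phi$ it is thus injective, with Jacobian bounded below. Flatness confines its values to a box of volume at most $Ch^{w_1}h^{w_2}h^{w_2-w_1}$. If $\bK=(K,K)$, fix $\vartheta$ and use the indices $(K-1,0)$ and $(0,K-1)$. If $d=1$, use the index $K-1$.

(ii) Let $e=\Phi\circ f-\Phi(y^0)-\Phi^0$ and $\varrho(y)=h+\sum_j|y_j|^{K_j}$. Taylor's formula and flatness give $|\partial^\alpha e|\le C\eta\,\varrho^{1-w\cdot\alpha}$ for $|\alpha|\le3$. Take a smooth dyadic partition into shells $\varrho\approx\Lambda h$, with $\Lambda\ge\Lambda_0$, and rescale $y_j$ by $(\Lambda h)^{w_j}$. The phase becomes $\Lambda(\Phi^0+O_{C^3}(\eta))$, and $\Phi^0$ has no critical point in the rescaled shell. Two integrations by parts bound the contribution of the shell by $CMh^{\sum w_j}/\Lambda$, because $\sum w_j\le1$.

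On the remaining core we use a product cutoff and rescale $y_j$ by $h^{w_j}$. As $h,\eta\to0$, and then $\Lambda_0\to\infty$, the core integral divided by $h^{\sum w_j}\mathcal A(0)e^{i\Phi(y^0)/h}$ tends to $\prod_j\int_\RR e^{is^{K_j}}\rd s$. This product is not zero. It remains to choose $\Lambda_0$ large and then $\eta$ small.
\end{proof}

We now construct an event on which the first layer is a suitable lens and the rest of the medium is weak. Let
\[
S^0(y)=\Phi^0(y)-\frac{|x-y|^2}{2L},\qquad B^0(z,y)=\frac z{z_*}S^0(y).
\]
We choose constants $z_*\le\eta_2\ll\eta_1\ll\eta$, all independent of $h$. Apply \eqref{eq:reg} with $D=K$ and $y_*=0$, and let $(B'^0,\theta^0)$ be the corresponding decomposition of $B^0$. For $k'$ and $R$ large, let $\mathcal E$ be the event
\[
\sup_{z\le z_*}\|B'-B'^0\|_{C^{k'}(\mathcal B')}\le\eta_2,\qquad
\sup_{z_*\le z\le L}\|\tilde B\|_{C^{k'}(|y|\le R)}\le\eta_2 .
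\]
It has positive probability by the support property, and it is independent of $\theta$. Suppose that $\mathcal E$ occurs and that $|\theta-\theta^0|\le\eta_1$. Lemma~\ref{lem:layer} gives $S=S^0+O(\eta_1)$ in $C^{K+4}(\mathcal B)$.

Consider the set $\Sigma=\{(y,\nabla S(y)):y\in\mathrm{supp}\,a\}$. The rays that start at $z_*$ near $\Sigma$ stay in $\{|y|\le R\}$ and are almost straight. Their final momenta are bounded by a constant $R'$. On the other hand,
\begin{equation}
\label{eq:miss}
\langle ae^{iS/h},g_\xi(z_*)\rangle=O(h^{10})\quad\text{w.o.p., if }\ \mathrm{dist}\big((y_{z_*},\xi_{z_*}),\Sigma\big)\ge c,\ |\xi|\le2/\tau .
\end{equation}
This follows from the Gaussian decay if $y_{z_*}$ is away from the support of $a$, and otherwise from integration by parts at the scale $\sqrt h$. Thus $\phi(L,x)=I_\chi+o(1)$, for a fixed cutoff $\chi$ equal to one on a large ball of radius greater than $R'$.

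For $R$ large, the map $\xi\mapsto y_{z_*}$ is close to $x-(L-z_*)\xi$ on a neighborhood of the support of $\chi$. The last two steps of the proof of Proposition~\ref{prop:rep} therefore apply in the plane $z_*$. They give, outside an event of probability $O(h^m)$ for every $m$,
\[
\phi(L,x)=h^{-d/2}\int\mathcal A\,e^{i\Phi/h}\rd y+o(1),\qquad\mathcal A=a\bar b,\quad\Phi=S-\Psi .
\]
By \eqref{eq:b0}, $\Psi=-|x-y|^2/(2L)+O(\eta_2)$ in $C^{K+4}(\mathcal B)$, up to a constant that we absorb in $\mathcal A$. Also by \eqref{eq:b0}, $\mathcal A$ satisfies the hypothesis of Lemma~\ref{lem:flat}(ii), with $M$ independent of the small constants. This fixes $\eta$, and we take $\eta_1$ so small that $\|\Phi-\Phi^0\|_{C^{K+4}(\mathcal B)}\le\eta$.

Condition on everything but $\theta$, and fix a frame $f$ with $|y^0|,|\vartheta|\le\eta_2$. By \eqref{eq:jac}, the map $\theta\mapsto\mathcal J(\Phi\circ f)(0)$ has derivative $I+O(\eta_2)$. It sends $\theta^0$ within distance $O(\eta_2)$ of $\mathcal J\Phi^0(0)$. The image of the ball $|\theta-\theta^0|\le\eta_1$ thus contains the ball of radius $\eta_1/2$ about $\mathcal J\Phi^0(0)$. The derivatives of $\Phi^0$ at $0$ with $w\cdot\alpha<1$ vanish, and the density of $\theta$ is bounded below on the ball. Hence $\Phi$ is flat in $f$ with conditional probability at least
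\[
c\prod_{0<w\cdot\alpha<1}h^{1-w\cdot\alpha}=c\,h^{\kappa_\bK+dw_d}.
\]
Integrate over $f$ and use Lemma~\ref{lem:flat}(i). We find that $\Phi$ is flat in some frame with probability at least $ch^{\kappa_\bK}$. Lemma~\ref{lem:flat}(ii) gives \eqref{eq:low}, and the proof of Theorem~\ref{thm} is complete. \qed

\begin{remark}
Berry's original setting is a single screen, for which
\[
\phi(L,x)=(2\pi ihL)^{-d/2}\int U(y)\,e^{i(B(1,y)+|x-y|^2/2L)/h}\,\rd y .
\]
This is already of the form \eqref{eq:rep}, with $S=B(1,\cdot)$. The last two subsections prove Theorem~\ref{thm} for this model too.
\end{remark}

\subsection{The empirical intensity covariance}

\begin{proof}[Proof of Proposition~\ref{prop:unstable}]
Fix a ball $\mathcal D$ with center $x_0$. Repeat the construction of Section~\ref{sec:low} with the perfect lens $S^0(y)=-|y-x_0|^2/(2L)$. This gives an event $\mathcal E'$ of positive probability, independent of $h$, on which all the rays that start near $\Sigma$ end in $\mathcal D$.

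By \eqref{eq:inv} and \eqref{eq:miss}, $\EE[1_{\mathcal E'}|\phi(L,x)|^4]\to0$, locally uniformly for $x\notin\mathcal D$. If $\mathcal D$ is disjoint from $A_o$, then $C_o\to0$ in probability on $\mathcal E'$.

If $\mathcal D\subset A_o$, the second bound in \eqref{eq:apriori} and the conservation of the norm show that $\int_{\mathcal D}|\phi(L)|^2\to\|U\|_2^2$ in probability on $\mathcal E'$. The Cauchy--Schwarz inequality then gives
\[
C_o\ge\frac{\|U\|_2^4}{|A_o|}\Big(\frac1{|\mathcal D|}-\frac1{|A_o|}\Big)-o(1),
\]
which exceeds $M$ when $\mathcal D$ is small.
\end{proof}

\section{Summary and Concluding Remarks}
\label{sec:con}

We have studied the regime of the white-noise paraxial model in which the beam radius and the correlation radius are comparable and the rays focus. The Gaussian moment theorem is replaced there by the universal law
\[
\EE\big[|\phi(L,x)|^{2n}\big]=h^{-\nu_d(2n)+o(1)},
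\]
with $\nu_d$ given by \eqref{eq:b1}--\eqref{eq:bB}. The empirical intensity covariance remains random, as anticipated in \cite{GS18}.

Let us give an informal interpretation. The field at a point is large when the phase is constant, up to $h$, on a small box in the plane of the mask. Each Taylor coefficient that must be small has a price in probability, while the freedom to move and tilt the box gives some of it back. A curved strip has more freedom than a box, but Proposition~\ref{prop:poly} shows that it never does better. In two dimensions only the phases $y_1^K+y_2^K$ and $y_1^{K+1}+y_2^K$ are therefore needed to attain the exponents.

Theorem~\ref{thm} determines the exponents but not the logarithmic factors, which are expected at the break points. In particular it says only that the second moment of the intensity grows more slowly than any power of $1/h$. We have also used the smoothness of the mask and of the medium, so Kolmogorov turbulence without an inner scale is not covered. Finally, the distance $L$ is fixed, and we have not described how the twinkling laws cross over to speckle as $L$ grows with $1/h$.

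\end{document}
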